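\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\hb}{\widehat\beta}
\newcommand{\hl}{\widehat\lambda}
\newcommand{\htau}{\widehat\tau}
\newcommand{\hS}{\widehat\Sigma}
\newcommand{\E}{\mathrm E}
\renewcommand{\P}{\mathrm P}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ST}{\mathrm{ST}}
\newcommand{\Sp}{\mathcal S^p}
\newcommand{\cI}{\mathcal I}
\newcommand{\cE}{\mathcal E}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator*{\argmin}{arg\,min}

\title{Optimal Rates for the Cross-Validated Lasso in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

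\begin{document}
\maketitle

\begin{abstract}
We prove that the Lasso tuned by $K$-fold cross-validation attains the minimax rate $\sqrt{s\log(ep/s)/n}$ in the prediction and $L^2$ norms and the minimax rate $s\sqrt{\log(ep/s)/n}$ in the $L^1$ norm, and that it selects $O(s)$ covariates. Here $n$ is the sample size, $p$ the number of covariates and $s$ the sparsity. This removes all extra logarithmic factors from the bounds of Chetverikov, Liao and Chernozhukov, under weaker assumptions. For sub-Gaussian covariates, the results hold when $s\log^2(ep/s)/n$ is small. In that range we also obtain an oracle inequality relative to the best penalty and, for isotropic covariates, we show that the worst-case squared error is asymptotically $K/(K-1)$ times the minimax value. For the prediction and $L^1$ norms the range is sharp: if $s\log^2(ep/s)/n\to\infty$, the cross-validated Lasso can be inconsistent in the prediction norm even though a well-tuned Lasso is rate-optimal.

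\medskip\noindent\emph{Keywords:} cross-validation, Lasso, minimax rates, oracle inequality, sparsity.
\end{abstract}

\section{Introduction}

The penalty parameter of the Lasso \cite{T96} is usually chosen by $K$-fold cross-validation, whereas most of the theory concerns penalties computed from the noise level and the dimensions of the problem. With a penalty of the second kind, the Lasso is minimax rate-optimal \cite{BRT09,LM18,BLT18}. We show that the same is true with cross-validation, and we find the sparsity level at which it stops being true.

We observe $n$ independent copies $(X_i,Y_i)$ of a pair $(X,Y)\in\R^p\times\R$, $p\ge2$, satisfying
\begin{equation}\label{eq:model}
Y=X'\beta+r(X)+\eps,\qquad \E[\eps\mid X]=0,\qquad \|\beta\|_0\le s .
\end{equation}
Here $s\ge1$ is an integer and $r(X)$ is an approximation error, which is zero in the exactly sparse model. The distribution of $(X,Y)$ may depend on $n$. The Lasso estimator is
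\begin{equation}\label{eq:lasso}
\hb(\lambda)\in\argmin_{b\in\R^p}\Big(\frac1n\sum_{i=1}^n(Y_i-X_i'b)^2+\lambda\|b\|_1\Big),
\end{equation}
and $\hl$ denotes the penalty chosen by $K$-fold cross-validation, with $K\geq2$ fixed. We write
\[
L=1+\log\big(1\vee(p/s)\big),\qquad t=\sqrt{L/n},\qquad \rho=\sqrt{sL/n},
\]
so that $L=\log(ep/s)$ when $s\le p$. The minimax rate is $\rho$ in the prediction and $L^2$ norms and $\sqrt s\rho$ in the $L^1$ norm \cite{RWY11,BLT18}.

To our knowledge, the best available bounds for $\hb(\hl)$ are those of Chetverikov, Liao and Chernozhukov \cite{CLC21}. For $r=0$ and Gaussian noise, their main theorem bounds the prediction norm of the error by
\begin{equation}\label{eq:clc}
C\sqrt{s\log(p/\alpha)/n}\times\sqrt{\log(pn)}
\end{equation}
with probability at least $1-\alpha-Cn^{-c}$. They obtain the same bound in the $L^2$ norm, a bound of order $s(\log^2p)(\log n)\log(pn)/\alpha$ on the number of selected covariates, and an $L^1$ bound that combines the two. Non-Gaussian noise is allowed if it is a smooth transformation of a Gaussian variable, at the price of a further power of $\log n$.

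We prove the following results.
\begin{enumerate}
\item Under conditions weaker than those of \cite{CLC21}, $\hb(\hl)$ attains the minimax rates in the prediction, $L^2$ and $L^1$ norms and has $O(s)$ non-zero components (Theorem \ref{thm:main} and Corollary \ref{cor:clc}). The noise needs $q>2$ moments and no smoothness. For sub-Gaussian covariates, the restriction on sparsity is $sL^2\le cn$.
\item For sub-Gaussian covariates, $\hb(\hl)$ performs within a constant factor of the Lasso with the best penalty, up to an additive term $\sqrt{\log p/n}$, also when the coefficients are not exactly sparse (Theorem \ref{thm:oracle}). For isotropic covariates, we find the leading term of the error (Theorem \ref{thm:constant}).
\item One might expect optimality whenever $sL/n\to0$, as for a well-tuned Lasso. This is false. If $sL^2/n\to\infty$, the prediction norm of the error need not even tend to zero (Theorem \ref{thm:failure}).
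\end{enumerate}
The positive results have a common explanation. The Lasso has a critical penalty level, proportional to the inverse square root of the sample size, below which it overfits. Cross-validation rejects penalties below the critical level of a \emph{training} sample. That level exceeds the critical level of the full sample by the factor $\sqrt{K/(K-1)}$, so the final fit is regularized with a margin.

Among the other work on this estimator, \cite{HM17} proves risk consistency for restricted candidate sets, and \cite{MM21} treats Gaussian designs with $p$ proportional to $n$. The papers \cite{LM12,CJ15,CC22} analyze modified procedures. Our argument draws on the theory for deterministic penalties. Bellec \cite{B18} introduced the noise barrier, a lower bound on the prediction error that we use below, and showed that the Lasso has a phase transition at a critical penalty. Lecu\'e and Shang \cite{LS26} obtain instance-wise rates for deterministic penalties and diagonal Gaussian designs; a condition of the form $s\log^2(p/n)\le cn$ also appears in their treatment of small penalties. That $K$-fold cross-validation overpenalizes because it trains on fewer observations was shown in a model selection setting by Arlot \cite{A08} and discussed for the Lasso by Lei \cite{L20}. Our counterexample rests on the fact, due to Wang, Donhauser and Yang \cite{WDY22}, that minimum $L^1$ norm interpolation of pure noise has out-of-sample risk of order $1/\log(p/n)$.

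Section \ref{sec:cv} defines the procedure, Section \ref{sec:cond} lists the conditions, and Section \ref{sec:main} states the main results. Section \ref{sec:general} gives bounds for the Lasso on either side of the critical level. Sections \ref{sec:proofs-main} and \ref{sec:proofs-general} contain the proofs, and Section \ref{sec:tech} states the published inequalities that they use.

\medskip
\textbf{Notation.} For $I\subset\{1,\dots,n\}$, let $\hS^I=|I|^{-1}\sum_{i\in I}X_iX_i'$ and $\|v\|_I=(v'\hS^Iv)^{1/2}$. The prediction norm $\|v\|_{2,n}$ is the case $I=\{1,\dots,n\}$, and the out-of-sample norm is $\|v\|_\Sigma=(v'\E[XX']v)^{1/2}$. The unit sphere of $\R^p$ is $\Sp$, and $\Sp(d)$ is the set of unit vectors with at most $d$ non-zero entries. We write $v_S$ for the subvector indexed by $S$, and $\|v\|_{(d)}=\max_{|S|\le d}\|v_S\|_2$. The soft-thresholding map $\ST_\tau$ replaces each $v_j$ by $\mathrm{sign}(v_j)(|v_j|-\tau)_+$. The support of $\beta$ is $T$.

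\section{Cross-Validation}\label{sec:cv}

Let $I_1,\dots,I_K$ be a partition of $\{1,\dots,n\}$ into folds of sizes $n_1,\dots,n_K$, and let $\Lambda_n\subset(0,\infty)$ be a finite set of candidate penalties. Neither depends on the data. Let $\hb_{-k}(\lambda)$ solve \eqref{eq:lasso} with the average taken over the training sample $I_k^c$. The cross-validated penalty is any
\[
\hl\in\argmin_{\lambda\in\Lambda_n}\sum_{k=1}^K\sum_{i\in I_k}\big(Y_i-X_i'\hb_{-k}(\lambda)\big)^2,
\]
and the estimator we study is the full-sample fit $\hb(\hl)$. If a Lasso problem has several solutions, we take one with at most $n$ non-zero components, chosen as a measurable function of the observations in that problem. Such a solution always exists \cite{T13}.

\section{Regularity Conditions}\label{sec:cond}

Fix constants $c_1,a\in(0,1)$, $C_1\ge1$ and $q>2$, and let $M_n=(\E\|X\|_\infty^q)^{1/q}$. The conditions involve two integers $1\le\ell\le m\le n$, which may depend on $n$, and a constant $A$, which the theorems require to be large.

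\begin{assumption}[Covariates]\label{as:cov}
(a) $\P(|X'v|\ge c_1)\ge c_1$ for all $v\in\Sp(n+\|\beta\|_0)$. (b) $\E(X'v)^2\le C_1$ for all $v\in\Sp(\ell)$. (c) With probability at least $1-C_1n^{-c_1}$, for all $k$ and $k'$,
\[
c_1\le\|v\|_{I_k}\le C_1\|v\|_{I_{k'}}\ \text{ for all }v\in\Sp(m),\qquad \|v\|_{I_k}\le C_1\ \text{ for all }v\in\Sp(\ell).
\]
\end{assumption}

\begin{assumption}[Growth condition]\label{as:growth}
(a) $n^{2/q}M_n^2\log(pn)\le C_1n^{1-c_1}$. (b) $m\ell\ge n\max(As,n^{c_1})$.
\end{assumption}

With $m=\ell$, these conditions ask for bounded sparse eigenvalues at a sparsity level of order $\sqrt{sn}$. We allow $\ell<m$ in order to cover every design considered in \cite{CLC21}.

\begin{assumption}[Noise and approximation error]\label{as:noise}
(a) $\E[\eps^2\mid X]\ge c_1$ and $\E[|\eps|^q\mid X]\le C_1$ almost surely. (b) $\sum_{i=1}^nr(X_i)^2\le C_1sL$ with probability at least $1-C_1n^{-c_1}$.
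\end{assumption}

\begin{assumption}[Candidate set]\label{as:grid}
We have $|\Lambda_n|\le C_1\log^{C_1}n$, and $\Lambda_n$ meets $[\lambda,\lambda/a]$ for every $\lambda\in[n^{-1/2},c_1]$.
\end{assumption}

\begin{assumption}[Dataset partition]\label{as:folds}
We have $n_k\ge c_1n$ for all $k$.
\end{assumption}

The noise may thus be heteroskedastic, discrete or heavy-tailed, and the candidate penalties may be arbitrarily small. We verify the assumptions in two settings.

\medskip\noindent\textbf{Condition CLC.} This denotes Assumptions 1--5 of \cite{CLC21}, where $r=0$, $q>4$ and $s_0=\|\beta\|_0\vee1$. They consist of our Assumptions \ref{as:cov}(a) and \ref{as:folds}; the bounds
\[
\sup\big\{\|v\|_\Sigma: v\in\Sp\big(n^{2/q+c_1}M_n^2s_0\log^3(pn)\big)\big\}\le C_1,\qquad n^{4/q}M_n^4s_0\log^4(pn)\le C_1n^{1-c_1};
\]
the candidate set $\{C_1a^l:l=0,1,\dots;\ a^l\ge c_1/n\}$; and a noise condition. The latter requires, among other things, that $\eps=Q(X,e)$ with $e\sim N(0,1)$ independent of $X$ and $c_1\le\partial Q/\partial e\le C_1(1+|e|^{r_0})$ for a constant $r_0$.

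\medskip\noindent\textbf{Condition SG.} For all $v\in\Sp$, we have $\|X'v\|_{\psi_2}\le C_1$ and $\E(X'v)^2\ge c_1$. In addition, $n^{2/q}\log^2(pn)\le C_1n^{1-c_1}$.

\begin{lemma}\label{lem:verify}
After an adjustment of $c_1$ and $C_1$ that does not depend on $A$, the following hold for every $A$ and all sufficiently large $n$.
(i) Condition CLC implies Assumptions \ref{as:cov}--\ref{as:folds} for every integer $s\in[s_0,s_0+2\log n]$.
(ii) Condition SG and Assumption \ref{as:folds} imply Assumptions \ref{as:cov} and \ref{as:growth} if $sL^2\le cn$, where $c>0$ depends only on $c_1,C_1,K$ and $A$.
\end{lemma}

\section{Main Results}\label{sec:main}

Throughout, $c$ and $C$ are positive constants that may change from line to line. Unless we say otherwise, they depend only on $c_1,C_1,K,a,q$ and on the parameter $\gamma$ or $\delta$ if one is present, and the same applies to $A$, $L_0$ and $D$ below. \emph{With high probability} means with probability at least $1-Ce^{-sL}-Cn^{-c}$.

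\begin{theorem}[Optimal Rates and Sparsity]\label{thm:main}
There is a constant $A$ such that under Assumptions \ref{as:cov}--\ref{as:folds}, with high probability, $\|\hb(\hl)\|_0\le Cs$ and the error $h=\hb(\hl)-\beta$ satisfies
\[
\|h\|_{2,n}+\|h\|_2+\|h\|_\Sigma\le C\sqrt{\frac{sL}{n}},\qquad \|h\|_1\le Cs\sqrt{\frac Ln}.
\]
\end{theorem}

Since $s$ is only an upper bound on $\|\beta\|_0$, it can be increased to reach a given confidence level. This yields a direct comparison with \eqref{eq:clc}.

\begin{corollary}[Bounds under Condition CLC]\label{cor:clc}
Suppose that Condition CLC holds and let $s=\|\beta\|_0\vee1$. For any $\alpha\in(0,1)$, with probability at least $1-\alpha-Cn^{-c}$,
\[
\|h\|_{2,n}+\|h\|_2+\|h\|_\Sigma+\frac{\|h\|_1}{\sqrt{s+\log(1/\alpha)}}\le C\sqrt{\frac{s\log(ep/s)+\log(1/\alpha)}{n}}
\]
and $\|\hb(\hl)\|_0\le C(s+\log(1/\alpha))$. Here the constants also depend on $r_0$.
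\end{corollary}

The key step is to locate $\hl$. Let $\omega_j^2=\E[X_j^2\eps^2]$, where $X_j$ is the $j$th covariate, and let
\[
N(u)=\sum_{j=1}^p\exp\Big(-\frac{u^2}{2\omega_j^2}\Big),\qquad u\ge0 .
\]
For $0<d\le p$, define $\theta_d$ by $N(\theta_d)=d$. For $s<p$, put $\theta=\theta_s$ and call $\lambda_c=2\theta/\sqrt n$ the \emph{critical level}. If all $\omega_j$ equal $\sigma$, then $\theta=\sigma\sqrt{2\log(p/s)}$.

\begin{theorem}[Lower Bound on the Penalty]\label{thm:penalty}
For every $\gamma\in(0,1/2)$ there are constants $A$ and $L_0$ such that if Assumptions \ref{as:cov}--\ref{as:folds} hold and $L\ge L_0$, then with high probability,
\[
\hl\ge(1-\gamma)\sqrt{\frac K{K-1}}\;\lambda_c .
\]
\end{theorem}

\begin{remark}[On the proof of Theorem \ref{thm:main}]
The proof in \cite{CLC21} bounds the errors of the training fits and transfers these bounds to the full sample through the degrees of freedom of the Lasso, which costs a logarithm. We use Theorem \ref{thm:penalty} instead. For small $\gamma$, it places $\hl$ above $\lambda_c$ by a fixed factor. In that region the Lasso is sparse, and its error is comparable to the bias of soft thresholding, up to $O(\rho)$. This bias is the same for the training samples and the full sample, so cross-validation controls it. The margin shrinks as $K$ grows and our constants may be large, so there is no conflict with the large selected models seen in the simulations of \cite{CLC21}.
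\end{remark}

The remaining three theorems concern sequences of models with $n\to\infty$. The first compares $\hl$ with the best penalty for a coefficient vector that need not be sparse. Effective sparsity is measured in the manner of \cite{CT07}.

\begin{theorem}[Oracle Inequality]\label{thm:oracle}
Let $Y=X'\beta^*+\eps$ with $\beta^*\in\R^p$, and suppose that Condition SG and Assumptions \ref{as:noise}(a), \ref{as:grid} and \ref{as:folds} hold. Let $s$ be the smallest positive integer such that $\sum_j\min(|\beta_j^*|^2,L/n)\le sL/n$, where $L$ is computed from $s$. Put $\mathcal L(\lambda)=\|\hb(\lambda)-\beta^*\|_2+\|\hb(\lambda)-\beta^*\|_{2,n}$. If $p/s\to\infty$ and $sL^2/n\to0$, then with probability tending to one,
\[
\mathcal L(\hl)\le C\inf_{\lambda>0}\mathcal L(\lambda)+C\sqrt{\frac{\log p}n}.
\]
\end{theorem}

\begin{theorem}[Exact Constant]\label{thm:constant}
Suppose that $r=0$, that Condition SG and Assumption \ref{as:noise}(a) hold, and that $\E[XX']=\Id$ and $\E[\eps^2\mid X]=\sigma^2$ for a constant $\sigma$. Suppose also that $n_k/n\to1/K$ for all $k$ and that, for every fixed $a<1$, Assumption \ref{as:grid} holds for large $n$. If $p/s\to\infty$ and $sL^2/n\to0$, then
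\[
\|\hb(\hl)-\beta\|_2^2=\sum_{j=1}^p\min\Big(\beta_j^2,\ \frac K{K-1}\cdot\frac{2\sigma^2\log(p/s)}n\Big)+o_P\Big(\frac{sL}n\Big),
\]
and the same expansion holds for $\|\hb(\hl)-\beta\|_{2,n}^2$.
\end{theorem}

\begin{remark}[The cost of cross-validation]
For Gaussian covariates and noise, the minimax squared error is asymptotic to $2\sigma^2s\log(p/s)/n$ when $s/p\to0$ and $s\log p/n\to0$ \cite{SC16,GGWM24}. By Theorem \ref{thm:constant}, the worst case of the cross-validated Lasso is larger by exactly the factor $K/(K-1)$. The excess is $25\%$ for five folds and about $11\%$ for ten.
\end{remark}

Under Condition SG, a suitable deterministic penalty gives the minimax rates as soon as $sL/n$ is small. Cross-validation needs more.

\begin{theorem}[Failure beyond the Threshold]\label{thm:failure}
Let $\chi\sim\mathrm{Bernoulli}(1/2)$, $U\sim N(0,\Id_s)$, $W\sim N(0,\Id_{p-s})$ and $\eps\sim N(0,1)$ be independent. Let $X=((1-\chi)U',\chi W')'$, $r=0$ and $\beta_j=1\{j\le s\}$. Suppose that Assumptions \ref{as:grid} and \ref{as:folds} hold, that $\log p\le n^{1/2-c_1}$, and that
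\[
sL/n\to0,\qquad sL^2/n\to\infty .
\]
Then $\|\hb(\hl)-\beta\|_{2,n}^2\to1/2$ in probability. Moreover, with probability tending to one, $\|\hb(\hl)\|_0\ge cn$ and $\|\hb(\hl)-\beta\|_1\ge c\sqrt{n/L}$.
\end{theorem}

\begin{remark}[What is sharp and what is open]
This design satisfies Condition SG, with $\E[XX']=\Id/2$. One may take, for instance, $p=n^2$ and $s=\lfloor n/\log^{3/2}n\rfloor$. Since $\sqrt{n/L}\gg s\sqrt{L/n}$, the condition $sL^2\le cn$ is sharp up to the constant for the prediction norm, the $L^1$ norm and sparsity. The $L^2$ error in this example is still $O_P(\rho)$. We do not know whether the $L^2$ and out-of-sample bounds of Theorem \ref{thm:main} hold for all sub-Gaussian designs when $n/L^2\ll s\ll n/L$. We also do not treat growing $K$, and in particular leave-one-out cross-validation.
\end{remark}

\section{General Bounds around the Critical Level}\label{sec:general}

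The results of this section do not involve $\hl$ and hold simultaneously for all penalties in the stated ranges. From now on we parametrize the Lasso by $\tau=\lambda/2$. Let $\cI$ consist of the full sample, the folds $I_k$ and the training samples $I_k^c$. For $I\in\cI$, let $h^I(\tau)$ be the Lasso estimator computed from $I$, minus $\beta$. Define the score and the thresholding bias by
\[
\xi^I=\frac1{|I|}\sum_{i\in I}X_i\big(r(X_i)+\eps_i\big),\qquad \Delta(\tau)=\Big(\sum_{j=1}^p\min(\beta_j^2,\tau^2)\Big)^{1/2}\le\sqrt s\,\tau .
\]
All three theorems assume Assumptions \ref{as:cov}--\ref{as:noise} and \ref{as:folds}, with $A$ large enough. The first shows that the largest entries of the score have the same size as if they were independent and Gaussian.

\begin{theorem}[Size of the Score]\label{thm:score}
For every $\delta\in(0,1)$ there are an integer $D$ and a constant $L_0$ such that if $L\ge L_0$, then $Ds\le p$ and, with high probability, for all $I\in\cI$ and all integers $d\in[Ds,p]$,
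\[
\Big|\sqrt{|I|/d}\;\|\xi^I\|_{(d)}-\theta_d\Big|\le\delta\sqrt L .
\]
\end{theorem}

\begin{theorem}[Above the Critical Level]\label{thm:above}
(a) For every $\gamma\in(0,1/2)$ there is a constant $L_0$ such that if $L\ge L_0$, then with high probability, for all $I\in\cI$ and all $\tau\ge(1+\gamma)\theta/\sqrt{|I|}$, we have $\|\xi^I\|_{(s)}\le C\rho$ and
\begin{equation}\label{eq:regular}
\|h^I(\tau)\|_0\le Cs,\qquad c\Delta(\tau)-C\rho\le\|h^I(\tau)\|_2\le C\Delta(\tau)+C\rho .
\end{equation}
(b) If $L\le L_1$, the same conclusions hold for all $\tau>0$, with $A$, $c$ and $C$ depending also on $L_1$.
\end{theorem}

\begin{theorem}[Below the Critical Level]\label{thm:below}
For every $\gamma\in(0,1/2)$ there are constants $L_0$ and $c_2\in(0,1)$ such that if $L\ge L_0$, then with high probability, for all $k$ and all $0<\tau\le(1-\gamma)\theta/\sqrt{n-n_k}$, the error $h=h^{I_k^c}(\tau)$ satisfies
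\[
\|h\|_{I_k}^2+\|h\|_2^2\ge cHt^2,\qquad\text{where }H=\min\big(se^{c_2L},\ m\ell/n\big).
\]
\end{theorem}

Since $\rho^2=st^2$, this lower bound exceeds $\rho^2$ by a large factor when $L$ and $A$ are large. This is where the full strength of the condition $m\ell\ge Asn$ is needed.

\section{Proofs for Sections \ref{sec:cond} and \ref{sec:main}}\label{sec:proofs-main}

We write $x\lesssim y$ for $x\le Cy$, and $x\asymp y$ if also $y\lesssim x$. We may assume that $n$ exceeds a large constant, since otherwise the probability bounds are empty. The assumptions give $m\ge\ell\ge\max(As,n^{c_1})$, $\omega_j\asymp1$, $M_n\gtrsim1$ and $t\lesssim n^{-c}$. In particular, $\theta\asymp\sqrt L$ if $L\ge2$.

The optimality conditions for $h=h^I(\tau)$ read
\begin{equation}\label{eq:kkt}
\hS^Ih=\xi^I-\tau z,\qquad \|z\|_\infty\le1,\qquad z_j=\mathrm{sign}(\beta_j+h_j)\ \text{ if }\beta_j+h_j\ne0 .
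\end{equation}
We truncate the score at $B=n^{1/q+c_1/4}M_n$. Let $\kappa=n^{-c_1/4}$ and
\[
\mu=\E\big[X\eps1\{\|X\eps\|_\infty\le B\}\big],\qquad Z_i=X_i\eps_i1\{\|X_i\eps_i\|_\infty\le B\}-\mu .
\]
Since $\E[X\eps]=0$ and $\E\|X\eps\|_\infty^q\le C_1M_n^q$, Assumption \ref{as:growth}(a) gives
\begin{equation}\label{eq:trunc}
Bt\lesssim\kappa,\qquad \|\mu\|_\infty\lesssim B/n\lesssim\kappa/\sqrt n,\qquad |\E Z_{ij}^2-\omega_j^2|\lesssim B^2/n\lesssim\kappa .
\end{equation}
Let $\cE$ be the event that $\max_i\|X_i\eps_i\|_\infty\le B$ and that the inequalities in Assumptions \ref{as:cov}(c) and \ref{as:noise}(b) hold. Then $\P(\cE)\ge1-Cn^{-c}$, and deterministic statements below are made on $\cE$. For $I\in\cI$,
\begin{equation}\label{eq:split}
\xi^I=\frac1{|I|}\sum_{i\in I}Z_i+\mu+\frac1{|I|}\sum_{i\in I}X_ir(X_i),\qquad \Big|\frac1{|I|}\sum_{i\in I}r(X_i)X_i'v\Big|\lesssim\rho\|v\|_I\ \text{ for all }v.
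\end{equation}
Each $\|\cdot\|_I^2$ is a convex combination of the $\|\cdot\|_{I_k}^2$. Together with the Cauchy--Schwarz inequality, this gives
\begin{equation}\label{eq:eig}
\|v\|_I\asymp\|v\|_2\ \text{ if }\|v\|_0\le\ell,\qquad\qquad \|\hS^Iv\|_{(\ell)}\lesssim\|v\|_I\ \text{ for all }v .
\end{equation}
Finally, let $h^k(\tau)=h^{I_k^c}(\tau)$ and
\[
V_k(\tau)=\|h^k(\tau)\|_{I_k}^2-2(\xi^{I_k})'h^k(\tau).
\]
Then $\htau=\hl/2$ minimizes $\sum_kn_kV_k(\tau)$ over $\Lambda_n/2$. Fix a constant $C_2\ge1$ such that $2\theta/\sqrt{|I|}\le C_2t$ for all $I\in\cI$ whenever $s<p$.

\subsection{Preliminary Lemmas}

\begin{lemma}\label{lem:large}
Suppose that $\|\xi^{I_k}\|_{(s)}\lesssim\rho$, that \eqref{eq:regular} holds for $I=I_k^c$ and some $\tau$, and that $A$ is large enough. Then $c\Delta(\tau)^2-C\rho^2\le V_k(\tau)\le C\Delta(\tau)^2+C\rho^2$.
\end{lemma}

\begin{proof}
The vector $h=h^k(\tau)$ has at most $Cs\le\ell$ non-zero entries. Hence $\|h\|_{I_k}\asymp\|h\|_2$ and $|(\xi^{I_k})'h|\lesssim\rho\|h\|_2$. The claim now follows from \eqref{eq:regular}.
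\end{proof}

\begin{lemma}\label{lem:small}
Suppose that Assumptions \ref{as:cov}--\ref{as:folds} hold, that $L$ and $A$ exceed sufficiently large constants, and let $H$ be as in Theorem \ref{thm:below}. With high probability, for all $k$ and all $\tau\in\Lambda_n/2$ with $\tau\le C_2t$,
\[
V_k(\tau)\ge c\big(\|h^k(\tau)\|_{I_k}^2+\|h^k(\tau)\|_2^2\big)-C(s+\sqrt H)t^2 .
\]
\end{lemma}

\begin{proof}
Fix $k$ and write $h(\tau)=h^k(\tau)$ and $\xi=\xi^{I_k}$. The vector $h(\tau)$ is independent of fold $k$ and has at most $n+\|\beta\|_0$ non-zero entries. By Assumption \ref{as:cov}(a) and Hoeffding's inequality, with probability at least $1-e^{-cn}$, at least $c_1n_k/2$ indices $i\in I_k$ satisfy $|X_i'h(\tau)|\ge c_1\|h(\tau)\|_2$. Thus $\|h(\tau)\|_{I_k}\gtrsim\|h(\tau)\|_2$ for all $\tau\in\Lambda_n/2$ with high probability. It remains to show that, for the values of $\tau$ in the statement,
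\begin{equation}\label{eq:cross}
|\xi'h(\tau)|\lesssim(\rho+H^{1/4}t)\|h(\tau)\|_{I_k}+\rho^2 .
\end{equation}

Suppose first that $p>n^{c_1/8}$. Then $H\ge\min(p^{c_2},n^{c_1})\ge n^c$. By Chebyshev's inequality, conditionally on all covariates and on the training responses,
\[
\Big|\frac1{n_k}\sum_{i\in I_k}\eps_iX_i'h(\tau)\Big|\le\frac{H^{1/4}}{\sqrt n}\|h(\tau)\|_{I_k}
\]
with probability at least $1-C/\sqrt H$. A union bound over $\Lambda_n$ and the inequality in \eqref{eq:split} give \eqref{eq:cross}.

Suppose now that $p\le n^{c_1/8}$. Then $p\le\ell$, so $\|\cdot\|_I\asymp\|\cdot\|_2$ on $\R^p$. Subtract the conditions \eqref{eq:kkt} at $\tau$ and $\tau'$, multiply by $h(\tau)-h(\tau')$, and use the monotonicity of the subdifferential of $\|\cdot\|_1$. This gives
\[
\|h(\tau)-h(\tau')\|_2\lesssim\sqrt p\,|\tau-\tau'| .
\]
For $v\in\Sp$, the variable $Z_i'v$ has bounded variance and satisfies $|Z_i'v|\le2B\sqrt p$. We also have $sL\le p$ and $Bp\lesssim\sqrt n$. Bernstein's inequality therefore gives $|n_k^{-1}\sum_{i\in I_k}Z_i'v|\lesssim\rho$ with probability at least $1-2e^{-2sL}$, while $|\mu'v|\lesssim n^{-1/2}$. Apply this, conditionally on the training sample, to the direction of $h(\tau')$ for each $\tau'=jt/p$, $1\le j\le\lceil C_2p\rceil$. Since $p\le e^{sL}$, we obtain from \eqref{eq:split} that with high probability $|\xi'h(\tau')|\lesssim\rho\|h(\tau')\|_2$ at all these points. Every $\tau\le C_2t$ is within $t/p$ of one of them, so that $\|h(\tau)-h(\tau')\|_2\lesssim t/\sqrt p$. By Theorem \ref{thm:above}, $\|\xi\|_2\le\lceil p/s\rceil^{1/2}\|\xi\|_{(s)}\lesssim\sqrt p\,t$. Hence $|\xi'h(\tau)|\lesssim\rho(\|h(\tau)\|_2+t)+t^2$, which gives \eqref{eq:cross}.
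\end{proof}

The next lemma is used only for Theorem \ref{thm:failure}. It extends the order of the upper bound in \cite{WDY22} from interpolation to all penalties. As in that paper, Gordon's inequality is the main tool.

\begin{lemma}\label{lem:pure}
Let $y\in\R^\nu$ and $G\in\R^{\nu\times p'}$ have independent $N(0,1)$ entries, where $\nu\to\infty$, $p'/\nu\to\infty$ and $\log(p'/\nu)=o(\sqrt\nu)$. Define $\vartheta$ by $\P(|N(0,1)|>\vartheta)=4\nu/p'$, so that $\vartheta^2\sim2\log(p'/\nu)$. With probability tending to one, for all $x>0$, every minimizer $b$ of $\|y-Gb\|_2^2+2x\|b\|_1$ satisfies
\[
\|b\|_2\le C/\vartheta,\qquad \|y-Gb\|_2^2\le2x\sqrt\nu/\vartheta,\qquad \|y-Gb\|_2+\vartheta\|b\|_1\ge\sqrt\nu/2 .
\]
\end{lemma}

\begin{proof}
All claims in this proof hold with probability tending to one. Note that $\sqrt\nu/\vartheta^2\to\infty$, so $\|y\|_2\le\sqrt\nu(1+\vartheta^{-2})$.

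\textbf{Step 1.} We construct an interpolator. Given $y$, the vector $g=G'y/\|y\|_2$ is standard Gaussian and independent of the projections $G_j^\perp$ of the columns of $G$ on the orthogonal complement of $y$. At least $3\nu$ indices satisfy $|g_j|>\vartheta$. By Lemma \ref{lem:wendel}, the origin is a convex combination of the vectors $\mathrm{sign}(g_j)G_j^\perp$ over these indices. So there is a vector $u$ with $\|u\|_1=1$, $Gu=(g'u)y/\|y\|_2$ and $g'u\ge\vartheta$. Rescaling gives $b^0$ with $Gb^0=y$ and $\|b^0\|_1\le\|y\|_2/\vartheta$.

Any minimizer $b$ has $\|b\|_1\le\|b^0\|_1$. Comparing it with $(\|b\|_1/\|b^0\|_1)b^0$, which has the same $L^1$ norm, gives
\begin{equation}\label{eq:pure-up}
\|y-Gb\|_2\le\Big(1-\frac{\|b\|_1}{\|b^0\|_1}\Big)\|y\|_2\le\|y\|_2-\vartheta\|b\|_1 .
\end{equation}
The residual $e=y-Gb$ satisfies $\|G'e\|_\infty\le x$ and $e'Gb=x\|b\|_1\ge0$. Hence $\|e\|_2^2\le e'y=e'Gb^0\le x\|y\|_2/\vartheta$, which proves the second claim.

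\textbf{Step 2.} For $w=(w_0,w_1)\in\R\times\R^{p'}$, let $\psi(w)=\vartheta\|w_1\|_1+4\sqrt\nu\|w_1\|_2/\vartheta$. Let $g=(g_0,g_1)$ now be a standard Gaussian vector in the same space. The normal tail satisfies $\P(|g_0|>\vartheta+u)\le e^{-\vartheta u}\P(|g_0|>\vartheta)$ for $u\geq0$, so $\E\|\ST_\vartheta(g_1)\|_2^2\le8\nu/\vartheta^2$. By Gaussian concentration, $\|\ST_\vartheta(g_1)\|_2\le4\sqrt\nu/\vartheta$, and then $g'w+\psi(w)\ge-|g_0|$ for all unit vectors $w$. Lemma \ref{lem:gordon}, applied to the matrix $[y,G]$ and evaluated in the direction $(1,-b)$, now gives, for all $b\in\R^{p'}$,
\begin{equation}\label{eq:pure-low}
\|y-Gb\|_2+\vartheta\|b\|_1+4\sqrt\nu\|b\|_2/\vartheta\ge\sqrt\nu\,(1-\vartheta^{-2})\sqrt{1+\|b\|_2^2}.
\end{equation}
For a minimizer, \eqref{eq:pure-up} and \eqref{eq:pure-low} give $(1-\vartheta^{-2})\sqrt{1+\|b\|_2^2}\le1+\vartheta^{-2}+4\|b\|_2/\vartheta$. Since $\sqrt{1+u^2}\ge1+\min(u,u^2)/3$ for $u\geq0$, this forces $\|b\|_2\le C/\vartheta$. Substituting this bound in \eqref{eq:pure-low} gives the third claim.
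\end{proof}

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:penalty}}

By Assumption \ref{as:grid}, there is a point $\tau_0\in\Lambda_n/2$ in $[C_2t,C_2t/a]$. It satisfies $\Delta(\tau_0)\lesssim\rho$. By Theorem \ref{thm:above} and Lemma \ref{lem:large}, with high probability,
\begin{equation}\label{eq:cvbound}
\sum_kn_kV_k(\htau)\le\sum_kn_kV_k(\tau_0)\le Cnst^2 .
\end{equation}
When $L\ge L_0$ we use part (a) of Theorem \ref{thm:above}, so the constant does not change if $L_0$ and $A$ are increased.

We prove Theorem \ref{thm:penalty} first. Let $k_*$ index a largest fold, so that $n-n_{k_*}\le n(K-1)/K$. Suppose that $\htau\le(1-\gamma)\theta/\sqrt{n-n_{k_*}}$. Apply Lemma \ref{lem:small} to every fold and Theorem \ref{thm:below} to fold $k_*$. This gives
\[
\sum_kn_kV_k(\htau)\ge nt^2\big(cH-Cs-C\sqrt H\big).
\]
Since $H/s\ge\min(e^{c_2L_0},A)$, this contradicts \eqref{eq:cvbound} once $L_0$ and $A$ are large enough. Theorem \ref{thm:penalty} follows.

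For Theorem \ref{thm:main}, take $\gamma=1/(8K)$ and the corresponding $L_0$. We have $(1-\gamma)/(1+\gamma)\ge1-1/(4K)\ge\sqrt{1-1/K}$. So if $L\ge L_0$, Theorem \ref{thm:penalty} gives $\htau\ge(1+\gamma)\theta/\sqrt n$, and \eqref{eq:regular} holds for the full sample at $\htau$. If $L<L_0$, the same is true by Theorem \ref{thm:above}(b).

Next, $\Delta(\htau)\lesssim\rho$. If $\htau\le\tau_0$, this holds because $\Delta$ is non-decreasing. If $\htau>\tau_0$, then Lemma \ref{lem:large} applies to every fold at $\htau$, and the bound follows from \eqref{eq:cvbound}. Thus $h=\hb(\hl)-\beta$ satisfies $\|h\|_0\le Cs\le\ell$ and $\|h\|_2\lesssim\rho$. The remaining bounds follow from \eqref{eq:eig}, Assumption \ref{as:cov}(b) and $\|h\|_1\le\|h\|_0^{1/2}\|h\|_2$. \qed

\subsection{Proofs of Lemma \ref{lem:verify} and Corollary \ref{cor:clc}}

For part (i) of the lemma, let $\Gamma=n^{2/q}M_n^2\log(pn)$. Condition CLC gives $\Gamma\gtrsim1$ and $\Gamma^2s_0\lesssim n^{1-c_1}$. Set
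\[
m=\lfloor n^{1-c_1/4}/\Gamma\rfloor,\qquad \ell=\lfloor n^{c_1/2}\Gamma s_0\rfloor .
\]
For large $n$, we have $\ell\le m\le n$ and $m\ell\ge n^{1+c_1/4}s_0/4$. This gives Assumption \ref{as:growth} for all $s\le s_0+2\log n$. Assumption \ref{as:cov}(b) holds by the choice of $\ell$.

Let $M=n^{1/q+c_1/16}M_n$ and $\widetilde X=X1\{\|X\|_\infty\le M\}$. Then $\widetilde X_i=X_i$ for all $i$ with probability at least $1-n^{-c}$. By Assumption \ref{as:cov}(a), $\E(\widetilde X'v)^2\ge c_1^3/2$ on $\Sp(m)$. Since $M^2m\log(pn)\le n^{1-c_1/8}$, Lemma \ref{lem:rz} applies to $\widetilde X$ on each fold, at sparsity level $m\wedge p$. It gives Assumption \ref{as:cov}(c).

If $e'$ is an independent copy of $e$, then
\[
c_1|e-e'|\le|Q(X,e)-Q(X,e')|\le C_1|e-e'|(1+|e|^{r_0}+|e'|^{r_0}).
\]
Together with $\E[\eps\mid X]=0$, this gives Assumption \ref{as:noise}(a). The other assumptions are immediate.

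For part (ii), Assumption \ref{as:cov}(a) follows from the Paley--Zygmund inequality, and Assumption \ref{as:cov}(b) is clear. Since $M_n^2\lesssim\log(ep)$, Assumption \ref{as:growth}(a) holds. Take $m=\ell=\lfloor c'n/L\rfloor$ with a small constant $c'$. If $sL^2/n$ is small, then $m\ge s$, so $d=m\wedge p$ satisfies $d\log(ep/d)\le c'n$. Lemma \ref{lem:subg} then gives Assumption \ref{as:cov}(c). Finally, $m\ell/n\asymp n/L^2\gtrsim n^{c_1}$, which gives Assumption \ref{as:growth}(b) when $sL^2/n$ is small enough.

For the corollary, we may assume that $\alpha\ge1/n$, since smaller values follow from $\alpha=1/n$. Write $L(s)$ for $L$ as a function of $s$, and let $C\geq e$ be the constant in the probability bound of Theorem \ref{thm:main}. Let $s'$ be the smallest integer $s'\ge s$ with $s'L(s')\ge\log(C/\alpha)$. Since $L(\cdot)$ is non-increasing and at least one,
\[
s'\le s\vee\lceil\log(C/\alpha)\rceil,\qquad s'L(s')\le sL(s)\vee2\log(C/\alpha).
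\]
By part (i) of the lemma, Theorem \ref{thm:main} applies with $s'$ in place of $s$, and it gives the claim. \qed

\subsection{Proof of Theorem \ref{thm:oracle}}

Let $\beta_j=\beta_j^*1\{|\beta_j^*|>t\}$ and $r(X)=X'(\beta^*-\beta)$. By the definition of $s$, we have $\|\beta\|_0\le s$ and $\|\beta^*-\beta\|_2\le\rho$. Assumption \ref{as:noise}(b) holds by Bernstein's inequality. Lemma \ref{lem:verify} and Theorem \ref{thm:main} then give $\mathcal L(\hl)\lesssim\rho$ with probability tending to one. If $s=1$, this is the claim. It remains to show that $\inf_\lambda\mathcal L(\lambda)\gtrsim\rho$ if $s\ge2$.

Let $w_j=\min(|\beta_j^*|^2,t^2)$. By the minimality of $s$, and because $L$ is non-increasing in $s$, we have $\sum_jw_j\ge(s-1)t^2\ge\rho^2/2$. The conditions \eqref{eq:kkt} hold with $\beta^*$ in place of $\beta$, $h=\hb(2\tau)-\beta^*$ and $\xi=n^{-1}\sum_iX_i\eps_i$. Theorem \ref{thm:score}, applied with $r=0$ and a small $\delta$, gives $\|\xi\|_{(Ds)}\ge2c_3t\sqrt{Ds}$ for a constant $c_3>0$. So if $\tau\le c_3t$, then by \eqref{eq:kkt} and \eqref{eq:eig},
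\[
\|h\|_{2,n}\gtrsim\|\xi\|_{(Ds)}-\tau\sqrt{Ds}\gtrsim\rho .
\]

Now let $\tau>c_3t$ and $J=\{j:|\xi_j|\le c_3t/2\}$. By Chebyshev's inequality, $\P(j\notin J)\lesssim1/L\to0$ uniformly in $j$. By Markov's inequality, $\sum_{j\in J}w_j\ge\rho^2/4$ with probability tending to one. This event does not depend on $\tau$. Let $J_1$ be the set of $j\in J$ with $\hb_j(2\tau)\ne0$. By \eqref{eq:kkt}, each $j\in J_1$ satisfies $|(\hS h)_j|\ge c_3t/2$, where $\hS$ is the full-sample Gram matrix. If $|J_1|\ge s/8$, then \eqref{eq:eig} gives $\|h\|_{2,n}\gtrsim\rho$. Otherwise $\|h\|_2^2\ge\sum_{j\in J\setminus J_1}w_j\ge\rho^2/8$. \qed

\subsection{Proof of Theorem \ref{thm:constant}}

Let $\tau_*^2=2\sigma^2K\log(p/s)/((K-1)n)$, so that $\theta/\sqrt{n-n_k}\sim\tau_*$. We must show that the squared error is $\Delta(\tau_*)^2+o_P(\rho^2)$. Fix $\gamma\in(0,1/(8K))$. By Lemma \ref{lem:verify}, the preceding results apply for large $n$.

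Let $I\in\cI$ and $\tau\ge\tau_I:=(1+\gamma)\theta/\sqrt{|I|}$, and put $h=h^I(\tau)$. Let $g$ and $g^0$ be as in Lemma \ref{lem:compare}. By the proof of Theorem \ref{thm:above}, both $g$ and $h$ have at most $Cs$ non-zero entries. The first claim of Lemma \ref{lem:compare} can be written as $\|h-g\|_2^2\le(h-g)'(\Id-\hS^I)h$. By Lemma \ref{lem:subg}, it gives $\|h-g\|_2\le o_P(1)\|h\|_2$. Moreover,
\[
\|g-g^0\|_2\le\|\xi_T^I\|_2+\|\ST_{\tau_I}(\xi^I)\|_2=O_P(\sqrt{s/n})=o_P(\rho).
\]
Here the first term is bounded through its second moment, and the second by \eqref{eq:trunc}, \eqref{eq:split} and \eqref{eq:soft} below, with $d=s$ and a small $\delta$. Therefore, uniformly in $\tau\ge\tau_I$,
\begin{equation}\label{eq:expand}
\|h^I(\tau)-g^0\|_2\le o_P(1)\big(\rho+\Delta(\tau)\big).
\end{equation}
The vector $g^0$ is supported on $T$ and has norm $\Delta(\tau)$, so
\[
|(\xi^{I_k})'h^k(\tau)|\le\|\xi_T^{I_k}\|_2\Delta(\tau)+C\rho\|h^k(\tau)-g^0\|_2 .
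\]
Using Lemma \ref{lem:subg} again, we obtain $V_k(\tau)=\Delta(\tau)^2+o_P(1)(\rho^2+\Delta(\tau)^2)$ uniformly in $\tau\ge(1+2\gamma)\tau_*$.

For large $n$, the set $\Lambda_n/2$ contains a point $\tau_1\in[(1+2\gamma)\tau_*,(1+3\gamma)\tau_*]$. We claim that $\Delta(\htau)^2\le\Delta(\tau_1)^2+o_P(\rho^2)$. This holds by monotonicity if $\htau\le\tau_1$, and by the expansion of $V_k$ otherwise. Theorem \ref{thm:penalty} gives $\htau\ge(1-\gamma)\tau_*$. Hence, with probability tending to one,
\[
(1-\gamma)^2\Delta(\tau_*)^2\le\Delta(\htau)^2\le(1+3\gamma)^2\Delta(\tau_*)^2+o_P(\rho^2).
\]
Now apply \eqref{eq:expand} to the full sample at $\htau$. Since $\Delta(\tau_*)\lesssim\rho$ and $\gamma$ is arbitrarily small, the expansion in the $L^2$ norm follows. Lemma \ref{lem:subg} transfers it to the prediction norm. \qed

\subsection{Proof of Theorem \ref{thm:failure}}

The hypotheses give $L\to\infty$ and $1\le n/s\le L^2$ for large $n$, so $\log(p/n)\sim L$. They also give
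\begin{equation}\label{eq:orders}
s/n+1/L+|\Lambda_n|/n=o(\rho^2).
\end{equation}
Each $X_i$ is supported either on $T$ or on $T^c$. The Lasso on a sample $I\in\cI$ therefore splits into two problems with a common penalty.

The problem on $T^c$ uses the $\nu\asymp n$ observations with $\chi_i=1$. It is the problem of Lemma \ref{lem:pure} with $x=|I|\tau$ and $\vartheta\asymp\sqrt L$. Thus $\|h^I_{T^c}(\tau)\|_2^2\lesssim1/L$ for all $\tau$, with probability tending to one. In the problem on $T$, the Gram matrix has eigenvalues in $[1/4,1]$ with probability tending to one, and $\|\xi_T^I\|_2=O_P(\sqrt{s/n})$. Lemma \ref{lem:compare}, applied to this problem with $S=T$, gives uniformly in $\tau$
\begin{equation}\label{eq:block}
c\sqrt s\,(1\wedge\tau)-o_P(\rho)\le\|h_T^I(\tau)\|_2\le C\sqrt s\,(1\wedge\tau)+o_P(\rho).
\end{equation}

Take $\tau_1\in\Lambda_n/2$ with $\tau_1\asymp n^{-1/2}$. By \eqref{eq:orders} and \eqref{eq:block}, $\|h^k(\tau_1)\|_2=o_P(\rho)$. Markov's inequality, conditionally on the training sample, then gives $V_k(\tau_1)=o_P(\rho^2)$. On the other hand, by Chebyshev's inequality and a union bound,
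\[
|(\xi^{I_k})'h^k(\tau)|\le O_P\big(\sqrt{|\Lambda_n|/n}\big)\|h^k(\tau)\|_{I_k}\quad\text{uniformly in }\tau\in\Lambda_n/2 .
\]
Hence $V_k(\htau)\ge\|h^k(\htau)\|_{I_k}^2/2-o_P(\rho^2)\ge\|h_T^k(\htau)\|_2^2/8-o_P(\rho^2)$. Since $\htau$ minimizes $\sum_kn_kV_k$, we obtain $\|h_T^k(\htau)\|_2=o_P(\rho)$. By \eqref{eq:block} and $t\to0$, it follows that $\htau=o_P(t)$.

Consider the full sample at $\htau$. By \eqref{eq:block}, the coordinates in $T$ contribute $o_P(\rho^2)$ to the squared prediction norm. Let $b=\hb_{T^c}(\hl)$ and use the notation of Lemma \ref{lem:pure}. That lemma gives
\[
\|y-Gb\|_2^2\lesssim n\htau\sqrt{n/L}=o_P(n).
\]
Since $\|y\|_2^2/n\to1/2$ in probability, so does $\|Gb\|_2^2/n$. This proves the first claim. The other two bounds in Lemma \ref{lem:pure} now give $\|b\|_1\gtrsim\sqrt{n/L}$ and $\|b\|_0\ge\|b\|_1^2/\|b\|_2^2\gtrsim n$. \qed

\section{Proofs for Section \ref{sec:general}}\label{sec:proofs-general}

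We keep the conventions and the notation of Section \ref{sec:proofs-main}. None of the results proved in its subsections is used here.

\subsection{Preliminary Lemmas}

The first lemma is a standard application of Maurey's sampling argument; compare \cite{RZ13,O16}.

\begin{lemma}\label{lem:transfer}
On $\cE$, for all $I\in\cI$, all $k$ and all $v\in\R^p$,
\[
\|v\|_2^2\lesssim\|v\|_I^2+\|v\|_1^2/m,\qquad \|v\|_I^2\lesssim\|v\|_{I_k}^2+\|v\|_1^2/m .
\]
\end{lemma}

\begin{proof}
Let $\bar v$ be the average of $m$ independent random vectors, each equal to $\|v\|_1\mathrm{sign}(v_j)$ times the $j$th basis vector with probability $|v_j|/\|v\|_1$. Then $\|\bar v\|_0\le m$, $\E\bar v=v$, and $\E\|\bar v\|_J^2\le\|v\|_J^2+C_1^2\|v\|_1^2/m$ for every $J\in\cI$. By Assumption \ref{as:cov}(c), $\|\bar v\|_2^2\lesssim\|\bar v\|_I^2\lesssim\|\bar v\|_{I_k}^2$. Take expectations and use Jensen's inequality.
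\end{proof}

\begin{lemma}\label{lem:compare}
Let $h=h^I(\tau)$, $g=\ST_\tau(\beta+\xi^I)-\beta$ and $g^0=\ST_\tau(\beta)-\beta$. Then
\[
(g-\hS^Ih)'(h-g)\ge0 .
\]
Suppose in addition that $\|v\|_I\asymp\|v\|_2$ for $v\in\{g,h\}$, and that $|\xi_j^I|\le\tau$ outside a set $S\supset T$. Then
\[
c\Delta(\tau)-C\|\xi_S^I\|_2\le\|h\|_2\le C\Delta(\tau)+C\|\xi_S^I\|_2 .
\]
\end{lemma}

\begin{proof}
The vectors $\xi^I-\hS^Ih$ and $\xi^I-g$ are subgradients of $\tau\|\cdot\|_1$ at $\beta+h$ and $\beta+g$, respectively. Monotonicity of the subdifferential gives the first claim. Expanding it gives $\|g\|_2^2+\|h\|_I^2\le g'h+g'\hS^Ih\lesssim\|g\|_2\|h\|_2$, so $\|h\|_2\asymp\|g\|_2$. Both $g$ and $g^0$ are supported on $S$, and $\ST_\tau$ is $1$-Lipschitz in each coordinate. Hence $\|g-g^0\|_2\le\|\xi_S^I\|_2$. Finally, $\|g^0\|_2=\Delta(\tau)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:score}}

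It suffices to prove the bound with $4\delta$ in place of $\delta$. Fix $I\in\cI$ and let $\zeta=|I|^{-1/2}\sum_{i\in I}Z_i$ and $F_d=\|\zeta\|_{(d)}$, for $s\le d\le p$. In this range $\theta_d\lesssim\sqrt L$.

\textbf{Step 1.} We bound $\E F_d$ from above. By Bernstein's inequality, $\P(|\zeta_j|>x)\le2e^{-f(x)}$, where
\[
f(x)=\frac{x^2}{2\E Z_{ij}^2+2Bx/\sqrt{|I|}} .
\]
Let $u=\theta_d+\delta\sqrt L$. By \eqref{eq:trunc}, $f(u)\ge(1-C\kappa)u^2/(2\omega_j^2)$. For large $n$, this gives $f(u)\ge\theta_d^2/(2\omega_j^2)$ and $f(u)/u\gtrsim\sqrt L$. Since $f(x)/x$ is increasing, $f(u+x)\ge f(u)+xf(u)/u$ for $x\ge0$. Integrating the tail gives $\E(|\zeta_j|-u)_+^2\le4e^{-f(u)}(u/f(u))^2$. So for $L\ge L_0$,
\begin{equation}\label{eq:soft}
\E\|\ST_{\theta_d+\delta\sqrt L}(\zeta)\|_2^2\le N(\theta_d)=d .
\end{equation}
As $F_d\le u\sqrt d+\|\ST_u(\zeta)\|_2$, we obtain $\E F_d\le\sqrt d\,(\theta_d+2\delta\sqrt L)$.

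\textbf{Step 2.} We show that $F_d=\sup_{v\in\Sp(d)}\zeta'v$ concentrates. Let $d_*=\min(d,1/\kappa)$ and note that $d_*\le\ell$. Splitting $v\in\Sp(d)$ into blocks of size $\ell$ gives $\E(\zeta'v)^2\lesssim\lceil d/\ell\rceil\lesssim d/d_*$. The summands of $\zeta'v$ are bounded by $b=2B\sqrt{d/|I|}\lesssim\kappa\sqrt{d/L}$, and $b\,\E F_d\lesssim\kappa d\le d/d_*$. Lemma \ref{lem:talagrand} with $x=c_4d_*L$, for a sufficiently small constant $c_4=c_4(\delta)$, gives
\begin{equation}\label{eq:conc}
\P\big(|F_d-\E F_d|>\delta\sqrt{dL}\big)\le2e^{-c_4d_*L}.
\end{equation}
Take $D\ge3/c_4$. For $d\ge Ds$ and large $n$, the right-hand side is smaller than $e^{-L}$. Since $p\le ne^L$, its sum over $Ds\le d\le p$ is at most $Ce^{-sL}+Cn^{-c}$.

\textbf{Step 3.} We show that $\E F_d\ge\sqrt d\,(\theta_d-2\delta\sqrt L)$ for $d\ge Ds$. Let $w=\theta_d-\delta\sqrt L$. We may assume that $w>\delta\sqrt L$, since otherwise the claim is trivial. We have $w/\theta_d\le1-c$. So for large $L$ and $n$, Lemma \ref{lem:kolmogorov} with a small $\eta$, applied to $\zeta_j$ and $-\zeta_j$, and \eqref{eq:trunc} give
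\[
\P(|\zeta_j|>w)\ge2\exp\big(-\theta_d^2/(2\omega_j^2)\big).
\]
The number of indices $j$ with $|\zeta_j|>w$ therefore has mean at least $2d$. It never exceeds $p$, so it is at least $d$ with probability at least $d/p\ge e^{-L}$. On this event $F_d\ge w\sqrt d$. The event in \eqref{eq:conc} has smaller probability, so $\E F_d\ge w\sqrt d-\delta\sqrt{dL}$.

\textbf{Step 4.} On $\cE$, splitting into blocks gives $\|v\|_I^2\lesssim\lceil d/\ell\rceil$ for $v\in\Sp(d)$. By \eqref{eq:trunc} and \eqref{eq:split},
\begin{equation}\label{eq:perturb}
\big\|\sqrt{|I|}\,\xi^I-\zeta\big\|_{(d)}\lesssim\kappa\sqrt d+\sqrt{\lceil d/\ell\rceil sL},
\end{equation}
with a constant that does not depend on $D$. If $d\ge Ds$ and $A\ge D$, then $\lceil d/\ell\rceil s\le2d/D$. So the left-hand side is at most $\delta\sqrt{dL}$ once $D$ and $n$ are large. We finally increase $L_0$ so that $Ds\le p$. Combining the four steps proves the theorem. \qed

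\subsection{Proof of Theorem \ref{thm:above}}

(a) Apply Theorem \ref{thm:score} with $\delta$ so small that $\delta\sqrt L\le\gamma\theta/2$, and let $d=Ds$. Write $\xi=\xi^I$ and $h=h^I(\tau)$. Since $\theta_d\le\theta$,
\[
\|\xi\|_{(d)}\le(1+\gamma/2)\theta\sqrt{d/|I|}\le\min\big(C\rho,\ (1-\gamma/4)\tau\sqrt d\big).
\]
Let $S$ be the union of $T$ and the indices of the $d$ largest values of $|\xi_j|$. Then $|S|\le2d$, $\|\xi_S\|_2\lesssim\min(\rho,\tau\sqrt s)$, and $|\xi_j|\le(1-\gamma/4)\tau$ outside $S$.

The cone and sparsity arguments are now the usual ones \cite{BRT09,BC13}. Multiplying \eqref{eq:kkt} by $h$ and using $z_jh_j=|h_j|$ for $j\notin T$ gives
\[
\|h\|_I^2+\frac{\gamma\tau}4\|h_{S^c}\|_1\le\big(\|\xi_S\|_2+\tau\sqrt{|S|}\big)\|h\|_2\lesssim\tau\sqrt s\,\|h\|_2 .
\]
Hence $\|h\|_1\lesssim\sqrt s\|h\|_2$. As $m\ge As$ with $A$ large, Lemma \ref{lem:transfer} gives $\|h\|_2\lesssim\|h\|_I$, and so $\|h\|_I\lesssim\tau\sqrt s$.

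If $j\notin S$ and $h_j\ne0$, then $|(\hS^Ih)_j|\ge\gamma\tau/4$ by \eqref{eq:kkt}. By \eqref{eq:eig}, any set $J$ of at most $\ell$ such indices satisfies $\tau\sqrt{|J|}\lesssim\|h\|_I\lesssim\tau\sqrt s$. Since $\ell\ge As$ with $A$ large, there are at most $Cs$ such indices in total. Thus $\|h\|_0\le Cs\le\ell$. The vector $g$ of Lemma \ref{lem:compare} is supported on $S$, so that lemma applies by \eqref{eq:eig} and gives \eqref{eq:regular}.

(b) Here $p\le e^{L_1}s\le\ell$ if $A\ge e^{L_1}$. We have $\E\|\zeta\|_2\lesssim\sqrt p$. Lemma \ref{lem:talagrand} with $b\lesssim\kappa\sqrt p$ and $x=\min(sL,1/\kappa)$ gives $\|\zeta\|_2\lesssim\sqrt{p+x}\lesssim\sqrt{sL}$ with high probability. The bound \eqref{eq:perturb} with $d=p$ does not require $L$ to be large, and it gives $\|\xi^I\|_2\lesssim\rho$. Now apply Lemma \ref{lem:compare} with $S=\{1,\dots,p\}$. \qed

\subsection{Proof of Theorem \ref{thm:below}}

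Let $I=I_k^c$, $\xi=\xi^I$ and $u=\sqrt{|I|}\,\tau\le(1-\gamma)\theta$. We apply Theorem \ref{thm:score} with a small $\delta$ to be chosen, and we put
\[
d_1=\big\lfloor N(u+2\delta\sqrt L)\big\rfloor,\qquad d_2=\big\lceil N\big((u-\delta\sqrt L)_+\big)\big\rceil .
\]
Since $\omega_j\asymp1$, we have $\log(N(u_1)/N(u_2))\asymp u_2^2-u_1^2$ for $0\le u_1\le u_2$, with constants that do not depend on $\delta$. If $2\delta\sqrt L\le\gamma\theta/2$, then $u+2\delta\sqrt L\le(1-\gamma/2)\theta$. So there is a constant $c_2\in(0,1)$, independent of $\delta$, for which the first inequality below holds. The second holds if $\delta$ is small enough:
\begin{equation}\label{eq:d1d2}
d_1\ge se^{2c_2L}/2,\qquad d_2\le4d_1e^{c_2L}.
\end{equation}
We fix such a $\delta$, and take $L_0$ and $A$ so large that $d_1\wedge\ell\ge Ds$.

We first bound $\|h\|_I$ from below, using the noise barrier inequality of \cite{B18}. Let $d=d_1\wedge\ell$. Then $\theta_d\ge u+2\delta\sqrt L$, so \eqref{eq:kkt}, \eqref{eq:eig} and Theorem \ref{thm:score} give
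\begin{equation}\label{eq:barrier}
\|h\|_I\gtrsim\|\hS^Ih\|_{(d)}\ge\|\xi\|_{(d)}-\tau\sqrt d\ge\delta\sqrt{dL/|I|}\gtrsim t\sqrt{d_1\wedge\ell}.
\end{equation}
It remains to convert this training error into an error on fold $k$ or in the $L^2$ norm.

Suppose that $d_1\ge\ell$. Since $\|h\|_0\le2n$, we have $\|h\|_1^2\le2n\|h\|_2^2$. Lemma \ref{lem:transfer} gives $\|h\|_I^2\lesssim(n/m)(\|h\|_{I_k}^2+\|h\|_2^2)$. By \eqref{eq:barrier},
\[
\|h\|_{I_k}^2+\|h\|_2^2\gtrsim(m\ell/n)\,t^2 .
\]

Suppose that $d_1<\ell$. We claim that at most $d_2$ indices satisfy $|\xi_j|>\tau$. If $u\le\delta\sqrt L$, this is trivial because $d_2=p$. Otherwise $\theta_{d_2}\le u-\delta\sqrt L$, and Theorem \ref{thm:score} gives $\|\xi\|_{(d_2)}\le\tau\sqrt{d_2}$, which proves the claim. Let $S$ be the union of these indices and $T$, so that $|S|\le2d_2$. By Theorem \ref{thm:score}, $\|\xi_S\|_2\lesssim t\sqrt{d_2}$, and we also have $\tau\lesssim t$. Multiply \eqref{eq:kkt} by $h$. The indices outside $S$ contribute non-positive terms, so
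\[
\|h\|_I^2\le\big(\|\xi_S\|_2+\tau\sqrt{|S|}\big)\|h\|_2\lesssim t\sqrt{d_2}\,\|h\|_2 .
\]
Together with \eqref{eq:barrier} and \eqref{eq:d1d2}, this gives $\|h\|_2^2\gtrsim t^2d_1^2/d_2\gtrsim se^{c_2L}t^2$. \qed

\section{Technical Lemmas}\label{sec:tech}

The following results are known. Unless stated otherwise, their constants are universal.

\begin{lemma}[Talagrand's inequality; see \cite{Bo02,KR05}]\label{lem:talagrand}
Let $W_1,\dots,W_n$ be i.i.d.\ centered random vectors and let $\mathcal V$ be a compact set. Suppose that $|W_i'v|\le b$ and $\sum_i\E(W_i'v)^2\le\sigma^2$ for all $v\in\mathcal V$. Then $F=\sup_{v\in\mathcal V}|\sum_iW_i'v|$ satisfies, for all $x>0$,
\[
\P\Big(|F-\E F|>C\sqrt{(\sigma^2+b\,\E F)x}+Cbx\Big)\le2e^{-x}.
\]
\end{lemma}

\begin{lemma}[Kolmogorov's inequality; Lemma 8.1 in \cite{LT91}]\label{lem:kolmogorov}
For every $\eta>0$ there are $c_\eta,C_\eta>0$ with the following property. Let $W_1,\dots,W_n$ be independent centered random variables with $|W_i|\le b$ and $\sum_i\E W_i^2=\sigma^2$. If $x\ge C_\eta\sigma$ and $xb\le c_\eta\sigma^2$, then $\P(\sum_iW_i>x)\ge\exp(-(1+\eta)x^2/(2\sigma^2))$.
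\end{lemma}

\begin{lemma}[Theorem 4.2 in the arXiv version of \cite{RZ13}]\label{lem:rz}
Suppose that $\|X\|_\infty\le M$ almost surely and that $\|v\|_\Sigma^2\ge\phi>0$ on $\Sp(m)$, where $m\le p$. If $x=CM^2m(\log p)/\phi$ satisfies $x\log^3x\le n$, then with probability at least $1-2\exp(-c\phi n/(M^2m))$, we have $1/2\le\|v\|_{2,n}/\|v\|_\Sigma\le3/2$ for all $v\in\Sp(m)$.
\end{lemma}

\begin{lemma}[Remark 5.40 in \cite{V12}, with a union bound over supports]\label{lem:subg}
Suppose that $\|X'v\|_{\psi_2}\le C_1$ on $\Sp$. If $d\le p$, $x>0$ and $d\log(ep/d)+x\le n$, then with probability at least $1-2e^{-x}$,
\[
\sup_{v\in\Sp(d)}\big|\|v\|_{2,n}^2-\|v\|_\Sigma^2\big|\le C\sqrt{(d\log(ep/d)+x)/n},
\]
where $C$ depends only on $C_1$.
\end{lemma}

\begin{lemma}[Gordon's inequality \cite{G88}; Theorem 3(i) in \cite{TOH15}]\label{lem:gordon}
Let $G\in\R^{\nu\times d}$, $g\in\R^d$ and $\widetilde g\in\R^\nu$ have independent $N(0,1)$ entries, and let $\psi$ be continuous. For every real $x$,
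\[
\P\Big(\min_{\|w\|_2=1}\big(\|Gw\|_2+\psi(w)\big)<x\Big)\le2\,\P\Big(\|\widetilde g\|_2+\min_{\|w\|_2=1}\big(g'w+\psi(w)\big)\le x\Big).
\]
\end{lemma}

\begin{lemma}[Wendel's theorem \cite{W62}]\label{lem:wendel}
The convex hull of $J$ independent standard Gaussian vectors in $\R^d$ misses the origin with probability $2^{-(J-1)}\sum_{i=0}^{d-1}\binom{J-1}i$. In particular, this probability tends to zero if $J\ge3d$ and $d\to\infty$.
\end{lemma}

\end{document}
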